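\documentclass[10pt]{amsart}
\usepackage[a4paper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Bochner--Riesz estimates with sharp logarithms in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exact logarithmic losses in the Bochner--Riesz problem at the critical exponent $2d/(d-1)$, in every dimension $d$. The Bochner--Riesz means of order $\lambda$ have norm comparable to $1/\lambda$. The logarithmic means of order $\beta$ are bounded if $\beta>1$ and unbounded if $\beta<1$. The multiplier of the $\delta$-annulus has $L_p$ norm comparable to $|\log\delta|^{(d-1)|1/p-1/2|}$ in the whole range $|1/p-1/2|\le 1/(2d)$. Consequently, the regularity of radial multipliers that Fern\'andez-Delgado and de la Salle derived from Perron trees is optimal.
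\end{abstract}

\maketitle

\section{Introduction}

Fefferman \cite{F} used Kakeya sets to show that the indicator function of the ball in $\R^d$, $d\ge2$, is a Fourier multiplier of $L_p$ only for $p=2$. The Bochner--Riesz problem asks how much it has to be smoothed. We consider the three operators
\[
B^\lambda=(1-|D|^2)_+^\lambda,\qquad
T_\beta=\Big|\log\frac{(1-|D|)_+}{2}\Big|^{-\beta},\qquad
S^\delta=\Phi\Big(\frac{|D|-1}{\delta}\Big),
\]
where $D=-i\nabla$, $\lambda,\beta>0$, and $\Phi\in C_c^\infty(-1,1)$ is real and nonzero. The critical exponents are $p_d=\frac{2d}{d-1}$ and its conjugate $p_d'$. They are the endpoints of the range $|\frac1p-\frac12|\le\frac1{2d}$.

Fern\'andez-Delgado and de la Salle \cite{FS} constructed Perron trees in every dimension. Using \cite{dlS}, they deduced that $T_\beta$ is unbounded on $L_p$ when $\beta<(d-1)|\frac1p-\frac12|$. They asked for the converse, as a logarithmic form of the Bochner--Riesz conjecture. At the critical exponents the converse fails, and our first result gives the true threshold, which does not depend on the dimension.

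\begin{theorem}\label{thm:critical}
Let $d\ge2$ and $p\in\{p_d,p_d'\}$. Then $T_\beta$ is bounded on $L_p(\R^d)$ if $\beta>1$, and unbounded if $\beta<1$. Moreover
\[\|B^\lambda\|_{L_p\to L_p}\simeq\lambda^{-1}\qquad(0<\lambda\le1).\]
\end{theorem}

For a single annulus, Perron trees give the correct answer in the whole range.

\begin{theorem}\label{thm:annulus}
Let $d\ge2$ and $|\frac1p-\frac12|\le\frac1{2d}$. For $0<\delta\le\frac18$,
\[\|S^\delta\|_{L_p\to L_p}\simeq|\log\delta|^{(d-1)|\frac1p-\frac12|}.\]
\end{theorem}

Strictly between the critical exponents, we prove the converse with $d$ in place of $d-1$.

\begin{theorem}\label{thm:interior}
Let $d\ge2$ and $|\frac1p-\frac12|<\frac1{2d}$. Then $T_\beta$ is bounded on $L_p(\R^d)$ if $\beta>d\,|\frac1p-\frac12|$.
\end{theorem}

So the threshold stays below $\frac12$ in the open range and jumps to $1$ at its endpoints. We do not decide the case $\beta=1$ of Theorem~\ref{thm:critical}. Nor do we close the gap between $d-1$ and $d$ in Theorem~\ref{thm:interior}.

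In the plane, the Bochner--Riesz conjecture was proved by Carleson and Sj\"olin \cite{CSj}, and the bound $|\log\delta|^{1/4}$ for $S^\delta$ on $L_4$ by C\'ordoba \cite{Co}. For finer planar results see \cite{Se,CSe}. We claim novelty only for $d\ge3$.

In higher dimension the conjecture was settled in October 2026, by OpenAI's proof of local smoothing \cite{OA} (see \cite{W} for an exposition). As reported in \cite[Remark 6.2]{Res}, that proof gives local smoothing at $p_d$ with the logarithmic exponent $2/p_d$. The standard consequences are as follows. The norm of $S^\delta$ on $L_{p_d}$ is $O(|\log\delta|^{2/p_d})$, the square of the bound in Theorem~\ref{thm:annulus}. The norm of $B^\lambda$ is $O(\lambda^{-2+1/d})$. Finally, $T_\beta$ is bounded for $\beta>(4d-2)|\frac1p-\frac12|$.

Theorems~\ref{thm:critical} and~\ref{thm:annulus} come from an endpoint estimate for Stein's square function, which we write in terms of the Schr\"odinger group. Fix $\chi\in C_c^\infty(\{\frac14<|\xi|<4\})$ equal to $1$ on $\{\frac12\le|\xi|\le2\}$. For $I\subset\R$, set
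\[\mathcal S_If=\Big(\int_I\big|e^{it\Delta/2}\chi(D)f\big|^2\frac{dt}{1+|t|}\Big)^{1/2}.\]

\begin{theorem}\label{thm:square}
For every $R\ge2$,
\[
\|\mathcal S_{\{|t|\le R\}}f\|_{p_d}\lesssim(\log R)^{1/2}\|f\|_{p_d},\qquad
\|\mathcal S_{\{R\le|t|\le2R\}}f\|_{p_d}\lesssim(\log R)^{1/p_d}\|f\|_{p_d}.
\]
\end{theorem}

The first inequality says that the logarithmic average in time is bounded with no loss at all. The second is the analogue, with an $L_2$ norm in time, of the sharp logarithmic local smoothing conjecture \cite[Conjecture 6.1]{Res}. We do not prove that conjecture itself.

\subsection{Application to radial Fourier multipliers}
Let $B^{s,b}_{p,q}(\R)$ be the Besov space with smoothness $s$ and logarithmic smoothness $b$, as in \cite[\S6.1]{FS}. By \cite[Corollary 1.5]{FS}, if $m(|D|)$ is bounded on $L_p(\R^d)$, then $m\circ\exp$ lies in $B^{0,b}_{\infty,\infty}(\R)$ for $b=(d-1)|\frac1p-\frac12|$. We show that this exponent is optimal, and we give a sufficient condition in the same scale.

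\begin{corollary}\label{cor:besov}
Let $|\frac1p-\frac12|\le\frac1{2d}$.
\begin{enumerate}
\item For every $b>(d-1)|\frac1p-\frac12|$, there is a multiplier $m(|D|)$ bounded on $L_p(\R^d)$ with $m\circ\exp\notin B^{0,b}_{\infty,\infty}(\R)$.
\item If $m$ is supported in $[\frac12,\frac32]$, then $\|m(-\Delta)\|_{L_p\to L_p}\lesssim\|m\|_{B^{1/2,b}_{2,1}}$ for $b=\frac{d-1}{2d}$. At $p=p_d$ this fails for every smaller $b$.
\end{enumerate}
\end{corollary}

\subsection{Idea of the proof}
By duality we have to estimate $\int V|u|^2$, where $V\in L_d(\R^d)$ and $u$ solves the Schr\"odinger equation. We embed $\R^d$ in $\R^d\times\C^d=(\R^3)^d$, so that each real line becomes the axis of a copy of $\R^3$. We then construct a function $w\ge0$ that is plurisuperharmonic in the quaternionic sense, and that blows up at least like $V(x)\log(1/|Y|)$ as the imaginary part $Y$ tends to $0$. Its Monge--Amp\`ere mass is $O(\int V^d)$, which bounds $w$ in $L_d$.

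Averaging $w$ against Gaussian wave packets of $u$ gives a superharmonic function on $\R^3$. The logarithmic singularity forces this function to dominate the Newtonian potential of the measure $(\int V|u(t)|^2)\,dt$ on the axis. This is where $dt/(1+|t|)$ comes from, and no logarithm is lost in this step.

The use of the quaternionic Monge--Amp\`ere operator in these problems is due to \cite{OA}. We know that manuscript only through secondary accounts, and some computations in Sections~\ref{sec:weight} and~\ref{sec:packets} may have counterparts in it. We use none of its results. The quaternionic formalism is that of Alesker \cite{A} and Wan--Wang \cite{WW}. We also borrow the translation argument of Bedford and Taylor \cite{BT}, an integration by parts of B\l ocki \cite{B}, and the passage from square functions to multipliers of Carbery, Gasper and Trebels \cite{CGT}.

\subsection*{Organization}
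Section~\ref{sec:notation} fixes notation. Section~\ref{sec:weight} constructs $w$, and Section~\ref{sec:packets} relates it to the Schr\"odinger group. Theorem~\ref{thm:square} is proved in Section~\ref{sec:square}. Section~\ref{sec:applications} deduces Theorems~\ref{thm:critical} and~\ref{thm:annulus} and Corollary~\ref{cor:besov}. Section~\ref{sec:interior} proves Theorem~\ref{thm:interior}, using a one-dimensional lemma from the Appendix.

\section{Definitions and notation}\label{sec:notation}

Implicit constants may depend on $d$, $p$, $\beta$ and the fixed cutoff functions. Note that $(p_d/2)'=d$. We set
\[A=\tfrac12(|D|^2-1),\qquad\gamma(x)=(1+|x|^2)^{-d}.\]
We fix a smooth even function $\kappa$, equal to $1$ on $[-1,1]$, supported in $[-2,2]$, and non-increasing on $[0,\infty)$.

Points of $\R^d\times\C^d$ are written $X=(x,Y)$, and $X_j=(x_j,Y_j)\in\R^3$. A function is \emph{invariant} if it is unchanged by the rotations $Y\mapsto e^{i\vartheta}Y$. Define
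\[
\DD_j=\begin{pmatrix}\partial_{x_j}&2\partial_{Y_j}\\2\partial_{\bar Y_j}&-\partial_{x_j}\end{pmatrix},\qquad
\HH\phi=(\DD_j\DD_k\phi)_{1\le j,k\le d}.
\]
For real $\phi$, the matrix $\HH\phi$ is Hermitian of size $2d$, and $\DD_j^2=\Delta_{X_j}$. For $S\in(\C^2)^d$ write $\DD\phi\,S=\sum_j(\DD_j\phi)S_j\in\C^2$. The chain rule reads
\begin{equation}\label{eq:chain}
S^*\HH(g\circ\phi)S=g'(\phi)\,S^*(\HH\phi)S+g''(\phi)\,|\DD\phi\,S|^2.
\end{equation}

A continuous function $\phi$ is \emph{plurisubharmonic} (psh) if $\HH\phi\ge0$ as a distribution. Equivalently, $\phi$ is subharmonic for each of the elliptic constant-coefficient operators $\operatorname{tr}(M\HH)$, $M>0$. Hence the maximum of two psh functions is psh. The rotations of $Y$ conjugate all the $\DD_j$ by one unitary matrix, so they preserve psh functions.

\subsection{The Monge--Amp\`ere operator}
Let $(e_{ja})$, with $1\le j\le d$ and $a=1,2$, be the basis of $\C^{2d}$, and put $\omega_j=e_{j1}\wedge e_{j2}$. We identify forms of top degree with scalars by setting $\omega_1\wedge\dots\wedge\omega_d=1$. Let $J$ be block diagonal with blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Let $\mathcal Q$ be the set of Hermitian matrices $H$ such that $JH$ is antisymmetric, and put $\Omega(H)=\frac12\sum(JH)_{ja,kb}\,e_{ja}\wedge e_{kb}$.

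The operators $d_a=\sum_{j,b}e_{jb}\wedge(\DD_j)_{ab}$ are anticommuting derivations of square zero. Since $\DD_j$ is traceless, we have $\HH\phi\in\mathcal Q$ and
\[\triangle\phi:=d_2d_1\phi=\Omega(\HH\phi).\]
If $\zeta$ depends only on $X_j$, then $\triangle\zeta=(\Delta\zeta)\,\omega_j$. The following facts are standard \cite{A,WW}.

\begin{lemma}\label{lem:forms}
\begin{enumerate}
\item If $H_1,\dots,H_d\in\mathcal Q$ are nonnegative, then $\Omega(H_1)\wedge\dots\wedge\Omega(H_d)\ge0$ and $\Omega(H_1)^d=d!\sqrt{\det H_1}$.
\item Let $T=\triangle\phi_1\wedge\dots\wedge\triangle\phi_{d-1}$. If all the functions are smooth and $f$ has compact support, then $\int f\,\triangle g\wedge T=\int g\,\triangle f\wedge T$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A nonnegative $H\in\mathcal Q$ is a sum of matrices $N^*N$, where $N$ is a row of $d$ quaternion blocks $\left(\begin{smallmatrix}a&b\\-\bar b&\bar a\end{smallmatrix}\right)$. The form $\Omega(N^*N)$ is the wedge product of the two rows of $N$. A product of $d$ such forms is the determinant of a matrix of quaternion blocks, which is nonnegative. The second assertion is the formula for the Pfaffian.

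(2) As $d_1T=d_2T=0$, both sides equal $-\int d_2f\wedge d_1g\wedge T$.
\end{proof}

\section{The construction of the weight}\label{sec:weight}

In the next two lemmas $0<\eta\le1$ and $\psi=\eta|X|^2/6$, so that $\HH\psi=\eta I$. We fix a smooth, compactly supported, invariant function $v\ge0$. A \emph{competitor} is a continuous function $w'\ge v$ such that $\psi-w'$ is psh. Let $w$ be the infimum of all competitors, and let $\phi=\psi-w$. The function $w$ is invariant. It increases when $\eta$ decreases or $v$ increases.

\begin{lemma}\label{lem:envelope}
The function $w$ is a compactly supported competitor, with $w\le\|v\|_\infty$ and $\|\nabla^2w\|_\infty\lesssim1+\|\nabla^2v\|_\infty$. If $\Gamma=\operatorname{supp}v\cap\{\HH(\psi-v)\ge0\}$, then almost everywhere
\[(\triangle\phi)^d-(\triangle\psi)^d\le1_\Gamma\,(\triangle(\psi-v))^d.\]
\end{lemma}
\begin{proof}
The constant $\|v\|_\infty$ is a competitor. So is $\eta|X-X^0|^2/6$ for $|X^0|$ large, and therefore $w$ has compact support. If $w'$ is a competitor, so is $w'(\cdot+a)+\|\nabla v\|_\infty|a|$. Hence $w$ is Lipschitz. Competitors are stable under finite minima, so by Dini's theorem $w$ is a locally uniform limit of competitors. It is therefore a competitor.

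It follows that $\frac12(w(\cdot+a)+w(\cdot-a))+\frac12\|\nabla^2v\|_\infty|a|^2$ is a competitor, so $\nabla^2w\ge-\|\nabla^2v\|_\infty I$. We also have $\Delta w\le\Delta\psi\le d$. Together these bound $\nabla^2w$.

Suppose that $w(X^0)>v(X^0)$, that $w$ has a second order Taylor polynomial $P$ at $X^0$, and that $\HH(\psi-P)>0$. Put $P_1=P+e(|X-X^0|^2-r^2/2)$. For small $e>0$, the function $\psi-P_1$ is psh. For small $r$, we then have $P_1>v$ on the ball $B(X^0,r)$, and $P_1>w$ near its boundary. Replacing $w$ by $\min(w,P_1)$ in this ball gives a competitor that is smaller at $X^0$, which is absurd.

Thus $(\triangle\phi)^d=0$ almost everywhere on $\{w>v\}$. Almost everywhere on $\{w=v\}$ we have $\nabla^2w=\nabla^2v$, and the inequality follows.
\end{proof}

\begin{lemma}\label{lem:energy}
Let $\rho_1,\dots,\rho_d\in C_c^\infty(\R^3)$ be nonnegative, and let $\zeta_j=(-\Delta)^{-1}\rho_j\ge0$ be their Newtonian potentials. Regard $\rho_j$ and $\zeta_j$ as functions of $X_j$. Then
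\[\int w^d\rho_1\cdots\rho_d\le d!\prod_{j=2}^d\|\zeta_j\|_\infty\int\zeta_1\big[(\triangle\phi)^d-(\triangle\psi)^d\big].\]
\end{lemma}
\begin{proof}
We use only that $w\ge0$ has compact support and bounded Hessian, and that $\psi-w$ is psh. By mollification we may assume that $w$ is smooth. Put $\sigma_j=-\triangle\zeta_j=\rho_j\omega_j$ and
\[I_k=\int w^k\,\sigma_1\wedge\dots\wedge\sigma_k\wedge(\triangle\phi)^{d-k}.\]
The left hand side is $I_d$. By \eqref{eq:chain}, $-\HH(w^k)\le kw^{k-1}\HH\phi$. So for $k\ge2$, Lemma~\ref{lem:forms} gives
\[I_k=-\int\zeta_k\,\triangle(w^k)\wedge\sigma_1\wedge\dots\wedge\sigma_{k-1}\wedge(\triangle\phi)^{d-k}\le k\|\zeta_k\|_\infty I_{k-1}.\]
Finally, with $T=\sum_{j=0}^{d-1}(\triangle\phi)^j\wedge(\triangle\psi)^{d-1-j}$,
\[I_1\le\int w\,\sigma_1\wedge T=-\int\zeta_1\,\triangle w\wedge T=\int\zeta_1\big[(\triangle\phi)^d-(\triangle\psi)^d\big].\qedhere\]
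\end{proof}

We call $V\in L_d(\R^d)$ \emph{regular} if it is smooth and positive, with $|\nabla V|+|\nabla^2V|\lesssim V$. In that case $\|V\|_\infty\lesssim\|V\|_d$. For example, if $0<\alpha\le1$ and $U\in L_{d/\alpha}$ is nonnegative and nonzero, then $(U*\gamma)^{1/\alpha}$ is regular, with constants depending only on $d$ and $\alpha$.

\begin{proposition}\label{prop:weight}
Let $V$ be regular. There are invariant functions $w_\epsilon\ge0$, for $0<\epsilon\le1$, increasing as $\epsilon\downarrow0$, with the following properties.
\begin{enumerate}
\item $\HH w_\epsilon\le0$, the Hessian of $w_\epsilon$ is bounded, and $\|w_\epsilon\|_\infty\lesssim\log(2/\epsilon)\|V\|_d$.
\item If $\epsilon^2\le h\le\frac14$ and $|Y|\le\sqrt h$, then $w_\epsilon(x,Y)\ge V(x)\log(1/h)$.
\item Let $Q=I_1\times\dots\times I_d$ be a cube of side $R\ge2$, and let $B\subset\C^d$ be a ball of radius $s\le1$. For every $j$,
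\[s^{-2d}\int_{Q\times B}w_\epsilon^d\lesssim\Big(\log\frac Rs\Big)^{d-1}\int V(x)^d\log\Big(2+\frac{R}{s+\dist(x_j,I_j)}\Big)dx.\]
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\varrho=(\epsilon^2+|Y|^2)^{1/2}$ and $\ell=\log(4/\varrho^2)$. For $L\ge1$, apply the two lemmas to
\[v=V(x)\,\kappa(|x|/L)\,\kappa(2|Y|)\,\ell(Y).\]
The matrix $\HH(-\ell)$ has the eigenvalue $4/\varrho^2$ with multiplicity $2d-2$, and the eigenvalue $4\epsilon^2/\varrho^4$ with multiplicity $2$. On the support of $v$ we have $\ell+|\nabla\ell|\lesssim1/\varrho$. So for $\eta$ small enough,
\[\HH(\psi-v)\le V\,\HH(-\ell)+CV\varrho^{-1}I\qquad\text{on }\operatorname{supp}v.\]
By Lemma~\ref{lem:forms}, on $\Gamma$ we get
\[(\triangle(\psi-v))^d\lesssim V^d\big(\epsilon^2\varrho^{-2d-2}+\varrho^{-2d+1}\big).\]
The last factor has integral $O(1)$ over $\{|Y|\le1\}\subset\C^d$, uniformly in $\epsilon$.

Let $B_k$ be the projection of $B$ on the $k$-th coordinate. Choose $0\le\rho_k\le s^{-2}$, equal to $s^{-2}$ on $I_k\times B_k$ and supported within distance $s$ of this set. Then
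\[\zeta_k(X_k)\lesssim\int_{\dist(t,I_k)\le s}\frac{dt}{s+|x_k-t|}\lesssim\log\Big(2+\frac R{s+\dist(x_k,I_k)}\Big).\]
Lemmas~\ref{lem:envelope} and~\ref{lem:energy}, with the index $j$ in place of $1$, give (3) for $w$.

Now let $\eta\downarrow0$ and then $L\uparrow\infty$. The functions $w$ increase, with uniform bounds on their values and Hessians. Their limit $w_\epsilon$ satisfies (1) and (3). It dominates $V\ell$ on $\{|Y|\le\frac12\}$, which gives (2).
\end{proof}

\section{Wave packets and superharmonic functions}\label{sec:packets}

We write points of $\R^3$ as $z=(t,\tau)\in\R\times\C$, and we call $\{\tau=0\}$ the axis. Off the axis, put $h=|\tau|$, $\theta=\tau/h$ and $c=Y/\tau\in\C^d$. For a Schwartz function $f$ on $\R^d$, define
\[F_zf(x,Y)=(\pi h)^{-d/2}\exp\Big(-\frac{|Y-\tau D|^2}{2h}-\frac{it|D|^2}2\Big)f(x).\]
By Plancherel's theorem, $F_z$ is an isometry into $L_2(\R^d\times\C^d)$. For a bounded, real, invariant function $b$, set
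\[G(z;f,g)=\int b\,F_zf\,\overline{F_zg}\,dX.\]
We write $F_h$ and $G_h$ when $z=(0,h)$, and $G_h^b$ when $b$ has to be specified. We abbreviate $G(z;f,f)$ to $G(z;f)$, and similarly for other forms. By invariance,
\[G(z;f,g)=G_h(e^{-itA}f,e^{-itA}g).\]
Finally, define $S_f\in(\C^2)^d$ by
\[(S_f)_j=\tfrac12\big((D_j+\bar c_j)F_zf,\ i\theta(D_j+c_j)F_zf\big),\qquad D_j=-i\partial_{x_j}.\]

\begin{lemma}\label{lem:identity}
Suppose that $b$ also has bounded Hessian. Then, off the axis,
\begin{align}
\Delta_zG(z;f)&=\frac12\int S_f^*(\HH b)S_f\,dX,\label{eq:laplacian}\\
\theta(\partial_h-i\partial_t)G(z;f,g)&=\int(\DD b\,S_f)_2\,\overline{F_zg}\,dX.\label{eq:gradient}
\end{align}
\end{lemma}
\begin{proof}
We compute on a pair of frequencies $\xi,\xi'\in\R^d$. Put
\[K=\exp\Big(ix\cdot(\xi-\xi')-\frac{it}2(|\xi|^2-|\xi'|^2)-\frac h2|c-\xi|^2-\frac h2|c-\xi'|^2\Big).\]
Write $x_0=t$ and $Y_0=\tau$, and let $\partial_x$ and $\partial_Y$ include these coordinates. Put $N=(1,\frac{\xi+c}2)$, and consider the vector fields
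\[\mathcal U=N\cdot\partial_x,\qquad\mathcal V=N\cdot\partial_Y,\qquad
Z_1=\overline{\mathcal U}+2i\theta\mathcal V,\qquad Z_2=2\overline{\mathcal V}-i\theta\,\mathcal U.\]
Let $N',\mathcal U',\mathcal V'$ be defined in the same way from $\xi'$, and put
\[Z_1'=\mathcal U'-2i\bar\theta\,\overline{\mathcal V'},\qquad Z_2'=2\mathcal V'+i\bar\theta\,\overline{\mathcal U'}.\]
The \emph{symmetry} that conjugates and exchanges $\xi$ with $\xi'$ fixes $K$ and exchanges $Z_a$ with $Z_a'$. We will use
\[\mathcal Vh=\frac{\bar\theta}2,\qquad\mathcal V\theta=\frac1{2h},\qquad\overline{\mathcal V}\theta=-\frac{\theta^2}{2h},\qquad\mathcal Vc=\frac{\xi-c}{2\tau},\qquad\overline{\mathcal V}c=0.\]

\emph{First order.} With $q=(\xi-\xi')\cdot(c-\xi')$, these formulas give
\[\mathcal UK=\tfrac i2qK,\qquad\overline{\mathcal U}K=\tfrac i2\bar qK,\qquad\mathcal VK=-\tfrac14\bar\theta\bar qK,\qquad\overline{\mathcal V}K=-\tfrac14\theta qK.\]
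Hence $Z_aK=0$, and by symmetry $Z_a'K=0$.

For $\varphi(z,X)$ smooth and compactly supported in $X$, put $[\varphi]=\int\varphi Kh^{-d}dX$. We have $\partial_\tau h^{-d}=-\frac d{2\tau}h^{-d}$ and $\sum_{j\ge1}\partial_{Y_j}N_j=\frac d{2\tau}$. So integration by parts gives $\int\mathcal V(\varphi K)h^{-d}dX=\partial_\tau[\varphi]$. In the same way $\overline{\mathcal V}$ gives $\partial_{\bar\tau}[\varphi]$, while $\mathcal U$ and $\overline{\mathcal U}$ give $\partial_t[\varphi]$. Therefore
\begin{equation}\label{eq:intertwine}
[Z\varphi]=Z[\varphi]\qquad\text{for }Z\in\{Z_1,Z_2,Z_1',Z_2'\},
\end{equation}
where on the right $Z$ acts on a function of $z$ alone.

\emph{Second order.} We claim that the operator
\[\mathcal L=\sum_{a=1,2}(Z_a'Z_a+Z_aZ_a')+\frac ih(Z_1'-Z_1)\]
has no first order part. It suffices to show that it annihilates the coordinates $Y_j,\bar Y_j,x_j$ for $0\le j\le d$.

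We have $Z_1Y_j=2i\theta N_j$, $Z_2'Y_j=2N_j'$ and $Z_1'Y_j=Z_2Y_j=0$. Since $Z_2N_j'=0$,
\[\mathcal LY_j=Z_1'(2i\theta N_j)+\frac{2\theta}hN_j=0.\]
By symmetry $\mathcal L\bar Y_j=0$. Next, $Z_1'x_j=N_j'$ and $Z_2x_j=-i\theta N_j$. With $n=(1,\frac{\xi+\xi'}2)$ we have $\mathcal VN'=\frac{n-N'}{2\tau}$ and $\mathcal V'N=\frac{n-N}{2\tau}$. Thus
\[\Big(Z_1Z_1'+Z_2'Z_2+\frac ihZ_1'\Big)x_j=\frac ih(n_j-N_j')-\frac ihn_j+\frac ihN_j'=0.\]
The other three terms of $\mathcal Lx_j$ are the images of these under the symmetry. This proves the claim.

Hence $\mathcal L\varphi=2\sum_a\nabla^2\varphi(Z_a',Z_a)$. On functions of $z$ this is $4\Delta_z$. On a function $\varphi(X)$ it is $2\,s(\xi')^*(\HH\varphi)s(\xi)$, where $s(\xi)_j=(\bar N_j,i\theta N_j)$. By \eqref{eq:intertwine} we have $\mathcal L[\varphi]=[\mathcal L\varphi]$, so
\[\Delta_z[\varphi]=\tfrac12\big[s(\xi')^*(\HH\varphi)s(\xi)\big].\]
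The case $Z=Z_2$ of \eqref{eq:intertwine} reads
\[(2\partial_{\bar\tau}-i\theta\partial_t)[\varphi]=\big[(\DD\varphi\,s(\xi))_2\big].\]
Integrate these identities against $\hat f(\xi)\overline{\hat g(\xi')}$. The functions $F_zf$ and $S_f$ are Schwartz in $X$, locally uniformly in $z$. So the resulting identities extend from $\varphi\in C_c^\infty$ to $b$ by approximation. Finally, $2\partial_{\bar\tau}=\theta\partial_h$ on functions of $(t,h)$.
\end{proof}

For $h\le1$, the form $G_h$ can be compared with ordinary weighted norms.

\begin{lemma}\label{lem:compare}
Let $0<h\le1$.
\begin{enumerate}
\item If $u$ is a Schwartz function with spectrum in $\{|\xi|\le4\}$, and $U\ge0$, then
\[\int U|u|^2\lesssim\int_{|Y|\le\sqrt h}(U*\gamma)(x)\,|F_hu|^2\,dX.\]
\item Let $0<\alpha\le1$ and $1-\frac2p=\frac\alpha d$. If $f\in L_p$ is supported in a cube $Q$ and $w\ge0$, then
\[G_h^{w^\alpha}(\chi(D)f)\lesssim\|f\|_p^2\int\gamma(y)\sup_B\Big(h^{-d}\int_{(Q+y)\times B}w^d\Big)^{\alpha/d}dy,\]
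where $B$ runs over the balls of radius $\sqrt h$ in $\C^d$.
\end{enumerate}
\end{lemma}
\begin{proof}
For fixed $Y$, the symbol of $F_h$ is
\[(\pi h)^{-d/2}e^{-|Y|^2/2h}\,e^{\re Y\cdot\xi-h|\xi|^2/2}.\]
On $\{|\xi|\le5\}$, the last factor and its inverse have $\xi$-derivatives of size $O(e^{C|Y|})$. After a smooth cutoff, their kernels are therefore $O(e^{C|Y|}\gamma)$. By Cauchy--Schwarz,
\[|u|^2\lesssim h^d\,\gamma*|F_hu(\cdot,Y)|^2\quad\text{for }|Y|\le\sqrt h,\]
and
\[|F_h\chi(D)f|^2\lesssim h^{-d}e^{-|Y|^2/2h}\,\gamma*|f|^2\quad\text{for all }Y.\]
Averaging the first inequality in $Y$ gives (1). For (2), insert the second inequality, cover $\C^d$ by balls of radius $\sqrt h$ with bounded overlap, and apply H\"older's inequality on each set $(Q+y)\times B$.
\end{proof}

\section{The square function estimate}\label{sec:square}

\begin{proposition}\label{prop:local}
Let $f\in L_{p_d}$ be supported in a cube $Q$ of side $R\ge2$. Then
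\[\|\mathcal S_\R f\|_{L_{p_d}(\R^d)}\lesssim(\log R)^{1/2}\|f\|_{p_d},\qquad
\|\mathcal S_\R f\|_{L_{p_d}(\R^d\setminus3Q)}\lesssim(\log R)^{1/p_d}\|f\|_{p_d}.\]
\end{proposition}
\begin{proof}
Let $U\ge0$ with $\|U\|_d=1$. Put $V=U*\gamma$, $u=\chi(D)f$ and
\[a(t)=\int U|e^{-itA}u|^2,\qquad G(z)=\lim_{\epsilon\to0}G^{w_\epsilon}(z;u),\qquad z_0=(0,1).\]
By Lemma~\ref{lem:compare}(2) and Proposition~\ref{prop:weight}(3),
\begin{equation}\label{eq:upper}
G(z_0)\lesssim\log R\,\|f\|_{p_d}^2.
\end{equation}
By \eqref{eq:laplacian}, $G$ is an increasing limit of nonnegative superharmonic functions off the axis. It is finite at $z_0$, so it is superharmonic there. By Lemma~\ref{lem:compare}(1) and Proposition~\ref{prop:weight}(2), there is $c_0>0$ such that
\[G(z)\ge2c_0\,a(t)\log(1/h)\qquad(0<h\le\tfrac14).\]

Let $a_1\in C_c^\infty(\R)$ with $0\le a_1\le a$, and put $P(z)=\int a_1(t')|z-(t',0)|^{-1}dt'$. This function is harmonic off the axis and tends to $0$ at infinity. For $h\le\frac14$ it equals $2a_1(t)\log(1/h)+O_{a_1}(1)$. So $G-c_0P$ is bounded below. A line is polar in $\R^3$, so $G-c_0P$ extends to a superharmonic function on $\R^3$. Its lower limit at infinity is nonnegative, and the minimum principle gives $G\ge c_0P$. Letting $a_1$ increase to the continuous function $a$, we obtain
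\begin{equation}\label{eq:lower}
\int U(\mathcal S_\R f)^2=\int\frac{a(t)}{1+|t|}\,dt\lesssim G(z_0).
\end{equation}
The first estimate follows from \eqref{eq:upper}, \eqref{eq:lower} and duality.

For the second, we may assume that $U$ is supported in $\{\dist(x_j,I_j)\ge R\}$ for some $j$, where $Q=\prod I_k$. The $L_d$ norm of $V$ on $\{\dist(x_j,I_j)\le R/2\}$ is then $O(R^{-1})$. So for $|y|\le R/4$ and every unit ball $B$, Proposition~\ref{prop:weight}(3) gives
\[\int_{(Q+y)\times B}w_\epsilon^d\lesssim(\log R)^{d-1}.\]
For the other $y$ we use the bound $(\log R)^d$, together with $\int_{|y|>R/4}\gamma\lesssim R^{-1}$. Thus \eqref{eq:upper} improves to $G(z_0)\lesssim(\log R)^{(d-1)/d}\|f\|_{p_d}^2$, and $\frac{d-1}d=\frac2{p_d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:square}]
Regard $\mathcal S_I$ as the norm of a convolution operator with values in $L_2(I,\frac{dt}{1+|t|})$.

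Let $I=\{|t|\le R\}$. By non-stationary phase, the part of the kernel in $\{|x|>16R\}$ has $L_1$ norm $O(1)$. Let $T$ be the convolution with the rest of the kernel. Tile $\R^d$ by cubes $Q$ of side $R$. The supports of the functions $T(1_Qf)$ have bounded overlap, so
\[\|Tf\|_{p_d}^{p_d}\lesssim\sum_Q\|T(1_Qf)\|_{p_d}^{p_d}.\]
Now apply the first estimate of Proposition~\ref{prop:local}.

Let $I=\{R\le|t|\le2R\}$. We may assume that $R$ is large. The kernel now has $L_1$ norm $O(1)$ outside $\{R/8\le|x|\le16R\}$. We argue in the same way with cubes of side $R/(20\sqrt d)$. This time $T(1_Qf)$ vanishes on $3Q$, so the second estimate applies.
\end{proof}

\section{Applications to Bochner--Riesz multipliers}\label{sec:applications}

Let $m$ be supported in $[-\frac14,\frac14]$, and write $m(s)=\int\check m(t)e^{-its}dt$. Then $m(A)f=\int\check m(t)e^{-itA}\chi(D)f\,dt$. By Cauchy--Schwarz,
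\begin{equation}\label{eq:CS}
\Big|\int_I\check m(t)e^{-itA}\chi(D)f\,dt\Big|\le\Big(\int_I|\check m(t)|^2(1+|t|)\,dt\Big)^{1/2}\mathcal S_If.
\end{equation}

\subsection{The annulus and Besov spaces}
Let $(W_k)_{k\ge0}$ be a Littlewood--Paley partition on $\R$. We use the following consequence of the Perron tree construction \cite[Theorem 6.2 and Lemma 6.3]{FS}. For $m$ real and bounded, and $1<p<\infty$,
\begin{equation}\label{eq:perron}
\|W_k*(m\circ\exp)\|_\infty\lesssim(1+k)^{-(d-1)|\frac1p-\frac12|}\,\|m(|D|)\|_{L_p\to L_p}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:annulus} and Corollary~\ref{cor:besov}]
Sum \eqref{eq:CS} over dyadic intervals. By Theorem~\ref{thm:square} and Plancherel's theorem,
\[\|m(A)\|_{L_{p_d}\to L_{p_d}}\lesssim\sum_{k\ge0}(1+k)^{1/p_d}\,2^{k/2}\|W_k*m\|_2=\|m\|_{B^{1/2,1/p_d}_{2,1}}.\]
By duality and interpolation, this gives the inequality in Corollary~\ref{cor:besov}(2).

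We have $S^\delta=m_\delta(A)$ with $|\check m_\delta(t)|\lesssim\delta(1+\delta|t|)^{-2}$. Hence $\|m_\delta\|_{B_{2,1}^{1/2,b}}\lesssim_b|\log\delta|^b$ for every $b$. This gives the upper bound of Theorem~\ref{thm:annulus} at $p_d$. The other exponents follow by duality and interpolation with $L_2$.

For the lower bound, let $\varphi(t)=\Phi((e^t-1)/\delta)$. The numbers $\|W_k*\varphi\|_\infty$ are $O(\min(2^k\delta,(2^k\delta)^{-1}))$, and their sum is at least $\|\Phi\|_\infty$. So one of them, with $2^k\simeq1/\delta$, is $\gtrsim1$. Now apply \eqref{eq:perron}. This proves Theorem~\ref{thm:annulus}, and with it the optimality in Corollary~\ref{cor:besov}(2).

Suppose that Corollary~\ref{cor:besov}(1) fails for some $b$. By the closed graph theorem, $\|m\circ\exp\|_{B^{0,b}_{\infty,\infty}}\lesssim\|m(|D|)\|_{L_p\to L_p}$. For $S^\delta$ this gives $|\log\delta|^b\lesssim|\log\delta|^{(d-1)|1/p-1/2|}$, a contradiction.
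\end{proof}

\subsection{The critical exponent}
For $R\ge16$, let $\mathcal M_R$ be the set of smooth functions $m$ supported in $[-\frac14,-\frac1R]$ such that $|m^{(k)}(s)|\le|s|^{-k}$ for $0\le k\le2d$.

Put $R_j=2^{2^j}$. Regard the symbols of $T_\beta$ and $B^\lambda$ as functions of $s=(|\xi|^2-1)/2$, and cut them with the functions $\kappa(R_js)-\kappa(R_{j+1}s)$, $j\ge2$. This gives
\begin{equation}\label{eq:decomposition}
T_\beta=E+C\sum_{j\ge2}2^{-j\beta}m_j(A),\qquad B^\lambda=E'+C\sum_{j\ge2}2^{-\lambda2^j}m_j'(A),
\end{equation}
with $m_j,m_j'\in\mathcal M_{R_{j+1}}$. The operators $E$ and $E'$ are Mikhlin multipliers, uniformly for $\lambda\le1$.

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
By duality we may take $p=p_d$.

\emph{Upper bounds.} For $m\in\mathcal M_R$, a dyadic decomposition gives
\[|\check m(t)|\lesssim(1+|t|)^{-1}(1+|t|/R)^{-1}.\]
Use \eqref{eq:CS} on $\{|t|\le R\}$ and on each set $\{2^kR\le|t|\le2^{k+1}R\}$. By Theorem~\ref{thm:square},
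\[\|m(A)\|_{L_p\to L_p}\lesssim\log R+\sum_{k\ge0}2^{-k}(k+\log R)^{1/p}\lesssim\log R.\]
By \eqref{eq:decomposition}, we get $\|T_\beta\|\lesssim\sum_j2^{j(1-\beta)}$ and $\|B^\lambda\|\lesssim1+\sum_j2^j2^{-\lambda2^j}\lesssim1/\lambda$.

\emph{Lower bounds.} We test on radial functions. For large $n$, and with $s=1-|\xi|$, define $f=\sum_{k=2}^nf_k$ and $g=\sum_{k=2}^ng_k$ by
\[\hat f_k(\xi)=4^ks\,\kappa(2^ks),\qquad\hat g_k(\xi)=\kappa(2^ks).\]
Write $\langle x\rangle=1+|x|$. The Fourier transform of the measure on the sphere is $\sum_\pm e^{\pm i|x|}a_\pm(|x|)$ for $|x|\ge1$, where $a_\pm$ are symbols of order $-\frac{d-1}2$. Use polar coordinates, integration by parts in $s$, and $\int s\,\kappa(s)\,ds=0$. This gives
\begin{align*}
|f_k(x)|&\lesssim\langle x\rangle^{-\frac{d-1}2}\min\big(2^{-k}\langle x\rangle,(2^{-k}\langle x\rangle)^{-2}\big),\\
|g_k(x)|&\lesssim2^{-k}\langle x\rangle^{-\frac{d-1}2}(1+2^{-k}|x|)^{-2}.
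\end{align*}
Summing over $k$,
\[|f(x)|\lesssim\langle x\rangle^{-\frac{d-1}2}(1+2^{-n}|x|)^{-1},\qquad|g(x)|\lesssim\langle x\rangle^{-\frac{d+1}2}(1+2^{-n}|x|)^{-1}.\]
Hence $\|f\|_p\|g\|_{p'}\lesssim n^{1/p}n^{1/p'}=n$.

Inside the unit ball $\hat f\hat g\ge0$. Moreover $\hat f\hat g\gtrsim n/s$ on the shell $\{2^{-n}\le s\le2^{-n/2}\}$. So if $m\ge0$ vanishes outside the ball and $m\ge\mu$ on this shell, then $\int m\hat f\hat g\gtrsim n^2\mu$. Therefore $\|m(D)\|_{L_p\to L_p}\gtrsim n\mu$.

For $T_\beta$ we may take $\mu\simeq n^{-\beta}$, so $T_\beta$ is unbounded if $\beta<1$. For $B^\lambda$ we take $n\simeq1/\lambda$ and $\mu\simeq1$.
\end{proof}

\section{Between the critical exponents}\label{sec:interior}

\begin{proposition}\label{prop:interior}
If $2<p<p_d$ and $m\in\mathcal M_R$, then $\|m(A)\|_{L_p\to L_p}\lesssim(\log R)^{1/2}$.
\end{proposition}

Interpolating with $L_2$ from exponents close to $p_d$, we get the bound $C_\varepsilon(\log R)^{d|1/p-1/2|+\varepsilon}$ for every $\varepsilon>0$. Theorem~\ref{thm:interior} then follows from \eqref{eq:decomposition} and duality.

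\begin{proof}
The kernel of $m(A)$ is $O(R^{2d}|x|^{-2d})$, so it has $L_1$ norm $O(1)$ on $\{|x|\ge R^2\}$. As in the proof of Theorem~\ref{thm:square}, we may assume that $f$ is supported in a cube of side $R^2$.

Let $\alpha=d(1-\frac2p)\in(0,1)$, let $U\ge0$ with $\|U\|_{d/\alpha}=1$, and put $V=(U*\gamma)^{1/\alpha}$. Set $h_0=1/R$, $h_1=R^2$ and $\epsilon=\sqrt{h_0}$. We use the forms $G$ attached to $b=(w_\epsilon+\sigma)^\alpha$, where $\sigma\in(0,1)$ is so small that $\sigma^\alpha\|f\|_2^2\le\|f\|_p^2$. Put
\[f_0=\chi(D)f,\qquad u_h=e^{hA}m(A)f_0,\qquad\Sigma=\int_{h_0}^\infty G_h(Au_h)\,h\,dh.\]
By Proposition~\ref{prop:weight} and Lemma~\ref{lem:compare},
\begin{equation}\label{eq:ends}
G_{h_0}(u_{h_0})\gtrsim(\log R)^\alpha\int U|u_{h_0}|^2,\qquad G_{h_0}(f_0)\lesssim(\log R)^\alpha\|f\|_p^2.
\end{equation}
We will show that
\begin{equation}\label{eq:two}
G_{h_0}(u_{h_0})\lesssim\|f\|_p^2+\Sigma\log R,\qquad\Sigma\lesssim G_{h_0}(f_0).
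\end{equation}
Together, \eqref{eq:ends} and \eqref{eq:two} give $\|u_{h_0}\|_p^2\lesssim\log R\,\|f\|_p^2$. This suffices, because $e^{-h_0A}\chi(D)$ is uniformly bounded on $L_p$.

Let $r_h(u)$ be the value of $-\Delta_zG(z;u)$ at $z=(0,h)$. By \eqref{eq:chain} and $\HH w_\epsilon\le0$,
\[-S^*(\HH b)S\ge\frac{1-\alpha}\alpha\,\frac{|\DD b\,S|^2}b.\]
So $r_h$ is a nonnegative form, by \eqref{eq:laplacian}. Write $G_h'=\partial_hG_h$. At $t=0$, the expression $(\partial_h-i\partial_t)G(z;u,u')$ equals
\[M_h(u,u')=G_h'(u,u')-G_h(Au,u')+G_h(u,Au').\]
By \eqref{eq:gradient} and Cauchy--Schwarz,
\begin{equation}\label{eq:M}
|M_h(u,u')|^2\le C_1\,r_h(u)\,G_h(u'),\qquad C_1=\frac{2\alpha}{1-\alpha}.
\end{equation}

\emph{The first inequality in \eqref{eq:two}.} Put $\Psi(h)=-hG_h'(u_h)$. Since $\Delta_z=\partial_t^2+\partial_h^2+h^{-1}\partial_h$, we have
\[r_h(u)=-G_h''(u)-h^{-1}G_h'(u)+2\re G_h(u,A^2u)-2G_h(Au).\]
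Using $\partial_hu_h=Au_h$ and \eqref{eq:M}, we find
\[\Psi'(h)=h\big(r_h(u_h)-2\re M_h(u_h,Au_h)\big)\ge-C_1\,h\,G_h(Au_h).\]
As $\|u_h\|_2\le e^{-h/R}\|f\|_2$, we have $\Psi(h)\to0$ at infinity. Therefore $\Psi(h)\le C_1\Sigma$ for $h\ge h_0$.

The function $g(h)=G_h(u_h)$ satisfies
\[g'(h)=-\frac{\Psi(h)}h+2\re G_h(Au_h,u_h)\ge-\frac{C_1\Sigma}h-2G_h(Au_h)^{1/2}g(h)^{1/2}.\]
Let $g^*$ be the maximum of $g$ on $[h_0,h_1]$, and let $L=\log(h_1/h_0)$. Integration and Cauchy--Schwarz give
\[g^*\le g(h_1)+C_1L\Sigma+2(L\Sigma g^*)^{1/2}.\]
Hence $g(h_0)\lesssim g(h_1)+L\Sigma$. Finally, $g(h_1)\le\|b\|_\infty e^{-2R}\|f\|_2^2\lesssim\|f\|_p^2$.

\emph{The second inequality in \eqref{eq:two}.} Put $\mu_h(s)=hs\,e^{hs}m(s)$, so that
\[\Sigma=\int_{h_0}^\infty G_h(\mu_h(A)f_0)\,\frac{dh}h.\]
For $k\le2$ we have $|\mu_h^{(k)}(s)|\lesssim|s|^{-k}\min(h|s|,(h|s|)^{-2})$. A dyadic decomposition then gives $|\check\mu_h(t)|\lesssim h^{-1}(1+|t|/h)^{-3/2}$.

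The function $G(\cdot\,;u)$ is bounded, nonnegative and superharmonic off the axis. So it extends superharmonically to $\R^3$, and its Riesz measure does not charge the axis. The Riesz decomposition reads
\begin{equation}\label{eq:riesz}
G_h(u)=G_\infty(u)+\int_0^\infty\!\!\int_\R\mathcal N(t,h,h')\,r_{h'}(e^{-itA}u)\,dt\,h'\,dh'.
\end{equation}
Here $G_\infty(u)$ is the limit of the means of $G(\cdot\,;u)$ over large spheres, and
\[\mathcal N(t,h,h')=\frac1{4\pi}\int_0^{2\pi}\big(t^2+|h-h'e^{i\vartheta}|^2\big)^{-1/2}d\vartheta.\]
This kernel satisfies
\begin{equation}\label{eq:kernel}
\frac1{|t|+h+h'}\lesssim\mathcal N(t,h,h')\lesssim\frac{\log(2+|1-h/h'|^{-1})}{|t|+h+h'}.
\end{equation}

The form $G_\infty$ is nonnegative, bounded on $L_2$, and invariant under $e^{-itA}$. So it is given by a positive operator commuting with $A$, and
\[\int_0^\infty G_\infty(\mu_h(A)f_0)\,\frac{dh}h\le\sup_s\int_0^\infty|\mu_h(s)|^2\,\frac{dh}h\;G_\infty(f_0)\lesssim G_\infty(f_0).\]

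Now fix $h'$. By \eqref{eq:laplacian}, $r_{h'}(u)=\|\Lambda u\|^2$, where $\Lambda$ is a linear map into a Hilbert space that is bounded on $L_2$ functions with spectrum in $\{|\xi|\le4\}$. Put $E(t)=\Lambda e^{-itA}f_0$ and $k_h(t)=\check\mu_h(-t)$. Then $\Lambda e^{-itA}\mu_h(A)f_0=k_h*E(t)$. The logarithm in \eqref{eq:kernel} has bounded integral for $dh/h$ on each dyadic interval. So Lemma~\ref{lem:line}, with $a=h_0+h'$, gives
\[\int_{h_0}^\infty\!\!\int\mathcal N(t,h,h')\|k_h*E\|^2\,dt\,\frac{dh}h\lesssim\int\frac{\|E\|^2\,dt}{|t|+h_0+h'}\lesssim\int\mathcal N(t,h_0,h')\|E\|^2\,dt.\]
Integrating against $h'\,dh'$ and using \eqref{eq:riesz}, we obtain $\Sigma\lesssim G_{h_0}(f_0)$.
\end{proof}

\appendix
\section{A weighted inequality on the line}

\begin{lemma}\label{lem:line}
Suppose that $|k_h(t)|\lesssim h^{-1}(1+|t|/h)^{-3/2}$ and $|\hat k_h(s)|\lesssim\min(h|s|,(h|s|)^{-1})$ for all $h>0$. For every $a>0$ and every bounded continuous function $E$ from $\R$ to a Hilbert space,
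\[\sum_{j\in\Z}\ \sup_{2^j\le h\le2^{j+1}}\int\frac{\|k_h*E\|^2}{|t|+h+a}\,dt\lesssim\int\frac{\|E\|^2}{|t|+a}\,dt,\]
with a constant independent of $a$.
\end{lemma}
\begin{proof}
Let $J_l=\{t:2^l\le|t|+a<2^{l+1}\}$ and $J_l^*=\bigcup_{|l'-l|\le2}J_{l'}$. Put $E_l=1_{J_l}E$ and $c_l=2^{-l/2}\|E_l\|_2$. The right hand side is comparable to $\sum c_l^2$, and $\|E_l\|_1\lesssim2^lc_l$.

Fix $h\in[2^j,2^{j+1}]$, and let $\|\cdot\|_*$ be the norm of $L_2(\frac{dt}{|t|+h+a})$. If $l\le j$, then
\[\|k_h*E_l\|_*\le2^{-j/2}\|k_h\|_2\|E_l\|_1\lesssim2^{l-j}c_l.\]
If $l>j$ and $t\notin J_l^*$, then $\dist(t,J_l)\gtrsim2^l+|t|$. So $\|k_h*E_l(t)\|\lesssim2^{j/2}(2^l+|t|)^{-3/2}\,2^lc_l$, and
\[\|1_{\R\setminus J_l^*}\,k_h*E_l\|_*\lesssim(l-j)^{1/2}\,2^{(j-l)/2}c_l.\]
By Young's inequality on $\Z$, these two families of terms contribute $O(\sum c_l^2)$.

For the remaining terms, the sets $J_l^*$ have bounded overlap. Hence
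\[\Big\|\sum_{l>j}1_{J_l^*}\,k_h*E_l\Big\|_*^2\lesssim\sum_l2^{-l}\int\min\big(2^j|s|,(2^j|s|)^{-1}\big)^2\,\|\hat E_l(s)\|^2\,ds.\]
The sum over $j$ of the right hand side is $O(\sum c_l^2)$, by Plancherel's theorem.
\end{proof}

\end{document}
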